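\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,mathtools}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\LL}{\mathrm{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The triangular Hilbert transform for nilpotent actions]{The triangular Hilbert transform for nilpotent actions and its polynomial Carleson operator are bounded up to a power of $\log\log N$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the bilinear ergodic Hilbert transform of two measure preserving transformations that generate a nilpotent group.
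In the commuting case this is the triangular Hilbert transform.
We show that its truncation to $|n|\leq N$ maps $\LL^p\times\LL^q$ to $\LL^r$, for $p,q>2$, with norm $O((\log\log N)^4)$,
even after taking a pointwise supremum over all polynomial modulations of a given degree.
The trivial bound $\log N$ is attained by a metabelian group.
The proof uses regularized least squares to decompose the operator into paraproducts with respect to two noncommuting filtrations.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The papers \cite{DT},\,\cite{Kov},\,\cite{KT} developed a theory of entangled singular integrals, in which several functions share a variable.
Kova\v{c} and Thiele \cite{KT} singled out as its main goal the \emph{triangular Hilbert transform}
\begin{equation}\label{eqtriangular}
\mathrm{p.v.}\int_{\R} f(x+t,y)\,g(x,y+t)\,\frac{dt}{t},
\end{equation}
the singular integral counterpart of the ergodic averages
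\begin{equation}\label{eqaverages}
\frac{1}{N}\sum_{n=0}^{N-1} f(T^n x)\,g(S^n x)
\end{equation}
for two commuting transformations.
For a decade the known general estimates for (\ref{eqtriangular}) grew with the number $L$ of dyadic scales retained in the kernel.
The trivial bound $O(L)$ was improved to $o(L)$ by Zorin-Kranich \cite{ZK}, following Tao \cite{Tao},
and to $O(L^{1/2})$ by Durcik, Kova\v{c}, and Thiele \cite{DKT}.
The recent preprints \cite{OAI1},\,\cite{OAI2} give the uniform bound $\LL^3\times\LL^3\to\LL^{3/2}$.

Commutativity is not the natural hypothesis for (\ref{eqaverages}).
Bergelson and Leibman \cite{BL} proved that these averages converge in norm whenever $T$ and $S$ generate a nilpotent group,
and that they can diverge if the group is only solvable.
In this paper we study the singular integral in the same generality.
The smallest noncommutative example comes from the Heisenberg group and acts on functions of three variables:
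\begin{equation}\label{eqheisenberg}
\mathrm{p.v.}\int_{\R} f(x+t,y,z)\,g(x,y+t,z+tx)\,\frac{dt}{t}.
\end{equation}
Linear singular Radon transforms on nilpotent groups were bounded by Christ \cite{Chr} and, on discrete groups of step two,
by Ionescu, Magyar, and Wainger \cite{IMW}.
We are not aware of any nontrivial estimate in the literature for the bilinear operator (\ref{eqheisenberg}).

We also allow the kernel to be multiplied by a polynomial phase that depends arbitrarily on the point at which the operator is evaluated.
This brings in the polynomial Carleson operator of Lie \cite{Lie} and the bi-Carleson operator of Muscalu, Tao, and Thiele \cite{MTT},
and it goes beyond the results of \cite{OAI1},\,\cite{OAI2} even when $T$ and $S$ commute.
In that case, and for linear phases, one obtains an instance of the three-dimensional simplex Hilbert transform,
for which \cite{DKT} gives a bound $O(L^{1-c})$.

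Our main result, Theorem \ref{theoremmain}, bounds all of these operators by $O((\log L)^4)$.
It holds for nilpotent groups of every step, for phases of every degree, and in both discrete and continuous time.
In terms of the length $N$ of the sum, $\log N$ is replaced with $(\log\log N)^4$.
Consequently, the operators with the non-integrable kernels $1/(n(\log\log|n|)^{\gamma})$, $\gamma>4$, are bounded,
and the corresponding series converge almost everywhere, uniformly in the phase.
We do not prove a bound independent of $N$ for the kernel $1/n$ itself. We expect that it holds.

The proof begins by reading $f$ along orbits of $T$ and $g$ along orbits of $S$.
The average of $f(T^n x)g(S^n x)$ over an interval is then an inner product of two sequences,
each of which is shared by all points of an orbit.
We fit both sequences, by least squares with a quadratic penalty, to the sequences that $g$ produces on nearby orbits.
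A resolvent identity expresses the average through inner products of the two coefficient vectors, with $O(\log L)$ values of the penalty.
The minimal losses are supermartingales, and strong convexity gives the coefficient vectors bounded quadratic variation.
This converts the operator into paraproducts.
The part of $g$ that is not fitted is negligible because the orbits of $T$ and $S$ form an expanding graph.
We deduce this from a count of closed words in a nilpotent group, using a theorem of Browning and Heath-Brown \cite{BHB}.
The same count shows that the phases that matter split into a part attached to the orbit of $T$ and a part attached to the orbit of $S$,
so that they can be absorbed into the functions.

Several ideas are borrowed.
Energies built from Gram matrices of the input functions underlie the telescoping identities of \cite{Kov},\,\cite{KT} and the work \cite{OAI1}.
The dyadic model is Petermichl's shift \cite{Pet}, and the removal of points near the boundaries of random cells follows Nazarov, Treil, and Volberg \cite{NTV}.
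The paraproducts are summed by the Rademacher--Menshov argument.
Our treatment of phases combines the grouping by a linearizing function from Fefferman \cite{Fef},
the principle from Bourgain \cite{Bou} that a maximum over many frequencies should cost only a power of the logarithm of their number,
and a path counting argument of the kind used by Gowers \cite{Gow}.
No result of \cite{OAI1},\,\cite{OAI2} is used.

\section{Formulation of the results}
\label{sectionformulation}

Throughout the paper we fix integers $s\geq 2$, $d\geq 1$ and exponents
\begin{equation}\label{eqexponents}
2<p,q<\infty,\qquad \frac1r=\frac1p+\frac1q .
\end{equation}
The notation $A\lesssim B$ means that $A\leq CB$, where $C$ depends only on $s,d,p,q$, unless we say otherwise.
The letters $C$ and $c$ denote large and small positive constants with the same dependence.
We write $e(t):=e^{2\pi i t}$, and $\mathcal{P}_d$ is the space of real polynomials of degree at most $d$.
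The cardinality of a finite set $E$ is $|E|$, and the average of a function $F$ over a finite interval $I\subseteq\Z$ is $[F]_I$.

Let $T$ and $S$ be invertible measure preserving transformations of a $\sigma$-finite measure space $X$.
For integers $1\leq a\leq b$ define
$$ \mathcal{C}_{a,b}(f,g)(x) := \sup_{\varphi\in\mathcal{P}_d}\ \max_{a\leq a'\leq b'\leq b}\
\bigg|\sum_{a'\leq|n|\leq b'} f(T^n x)\,g(S^n x)\,\frac{e(\varphi(n))}{n}\bigg| . $$

\begin{theorem}[Nilpotent triangular Hilbert transform]\label{theoremmain}
If $T$ and $S$ generate a nilpotent group of class at most $s$, then
\begin{equation}\label{eqmain}
\|\mathcal{C}_{a,b}(f,g)\|_{\LL^r(X)} \lesssim \Big(\log\log\frac{16b}{a}\Big)^{4}\,\|f\|_{\LL^p(X)}\|g\|_{\LL^q(X)} .
\end{equation}
\end{theorem}

The next theorem collects two consequences. Part (a) is a statement of Wiener--Wintner type, while Part (b) applies to (\ref{eqheisenberg}).

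\begin{theorem}\label{theoremconsequences}
\rule{1mm}{0mm}
\begin{itemize}
\item[(a)]
Let $T,S$ be as in Theorem \ref{theoremmain}, $f\in\LL^p(X)$, $g\in\LL^q(X)$, and $\gamma>4$.
For almost every $x\in X$ the sums
$$ \sum_{16\leq|n|\leq N} f(T^n x)\,g(S^n x)\,\frac{e(\varphi(n))}{n(\log\log|n|)^{\gamma}} $$
converge as $N\to\infty$, uniformly in $\varphi\in\mathcal{P}_d$.
The supremum of their moduli over $N$ and $\varphi$ has $\LL^r$ norm $\lesssim\|f\|_{\LL^p}\|g\|_{\LL^q}$, with a constant that also depends on $\gamma$.
Moreover, $\mathcal{C}_{1,N}(f,g)=o((\log\log N)^\gamma)$ almost everywhere.
\item[(b)]
Let $(T^t)_{t\in\R}$ and $(S^t)_{t\in\R}$ be measurable measure preserving flows that act continuously on $\LL^p(X)$ and $\LL^q(X)$
and generate a nilpotent group of class at most $s$.
Then Estimate \emph{(\ref{eqmain})} holds for all real $0<a<b$, with the sums in $\mathcal{C}_{a,b}$ replaced by
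$$ \int_{a'\leq|t|\leq b'} f(T^t x)\,g(S^t x)\,e(\varphi(t))\,\frac{dt}{t} . $$
\end{itemize}
\end{theorem}

Theorem \ref{theoremmain} will follow from an estimate for a dyadic model.
Let $G$ be the free nilpotent group of class $s$ on two generators, which we again call $T$ and $S$.
It is equipped with the counting measure and with the distance $\dist(x,y)$ equal to the word length of $xy^{-1}$.
Let $r_j$ be the dimension of the component of degree $j$ in the free Lie algebra on two generators.
By the formula of Bass \cite{Bas}, the closed balls satisfy
\begin{equation}\label{eqgrowth}
R^D\lesssim|B(x,R)|\lesssim R^D \quad\textrm{for } R\geq 1,\qquad D:=\sum_{j=1}^{s} j\,r_j .
\end{equation}
Let $\pi\colon G\to\Z$ be the homomorphism with $\pi(T)=\pi(S)=1$. We think of $\pi(x)$ as the time at $x$.
For $f,g\colon G\to\mathbb{C}$ and $x\in G$ define two functions on $\Z$ by
$$ f_x(n):=f(T^{\,n-\pi(x)}x),\qquad g_x(n):=g(S^{\,n-\pi(x)}x) . $$
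The first function of a pair is always read along $T$ and the second one along $S$.
The entangled structure is expressed by the identities $f_{Tx}=f_x$ and $g_{Sx}=g_x$.

A \emph{grid} is determined by integers $L\geq2$, $\ell\geq1$, and $\omega$.
For $0\leq k\leq L$ set $N_k:=4^{L-k}\ell$.
The intervals of \emph{generation} $k$ are the sets $\Z\cap[\omega+iN_k,\omega+(i+1)N_k)$, $i\in\Z$,
and $I_k(x)$ denotes the one that contains $\pi(x)$.
An interval $I$ of generation $k<L$ has four children.
Let $\mathbf{h}_I$ take the values $1,1,-1,-1$ on them, from left to right, and let $\widetilde{\mathbf{h}}_I$ take the values $1,-1,-1,1$.
For $0\leq k<L$ define
$$ \Delta_k^{\varphi}(f,g)(x) := \widetilde{\mathbf{h}}_I(\pi(x))\,\big[f_x\,g_x\,e(\varphi)\,\mathbf{h}_I\big]_I,\qquad I=I_k(x). $$
We omit $\varphi$ from the notation when it is zero.

\begin{theorem}[Dyadic model]\label{theoremdyadic}
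For every grid,
$$ \bigg\|\sup_{\varphi\in\mathcal{P}_d}\ \max_{0\leq k_0\leq k_1\leq L}\Big|\sum_{k_0\leq k<k_1}\Delta_k^{\varphi}(f,g)\Big|\,\bigg\|_{\ell^r(G)}
\lesssim (\log L)^4\,\|f\|_{\ell^p(G)}\|g\|_{\ell^q(G)} . $$
\end{theorem}

Section \ref{sectionreduction} derives Theorem \ref{theoremmain} from Theorem \ref{theoremdyadic},
and Section \ref{sectionfiltrations} contains the counting estimate.
Theorem \ref{theoremdyadic} is proved in Sections \ref{sectionparaproducts} and \ref{sectionphases}.
In Section \ref{sectionconsequences} we prove Theorem \ref{theoremconsequences} and show that ``nilpotent'' cannot be replaced with ``solvable''.

\section{Reduction to the dyadic model}
\label{sectionreduction}

\subsection{Transference}
It is enough to prove Theorem \ref{theoremmain} for $X=G$, by the argument of Calder\'{o}n \cite{Cal}.
Indeed, $G$ acts on $X$. For $x\in X$ restrict the functions $y\mapsto f(yx)$ and $y\mapsto g(yx)$ to $B(\mathrm{id},2b)\subseteq G$.
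The operator $\mathcal{C}_{a,b}$ applied to these restrictions equals $\mathcal{C}_{a,b}(f,g)(yx)$ at each $y\in B(\mathrm{id},b)$.
We raise the estimate on $G$ to the power $r$, integrate in $x$, and use H\"{o}lder's inequality and (\ref{eqgrowth}).

\subsection{Averaging over grids}
Let $X=G$. The maximal function
$$ M(f,g)(x):=\sup_{N\geq1}\frac1N\sum_{|n|\leq N}|f(T^n x)\,g(S^n x)| $$
maps $\ell^p\times\ell^q$ to $\ell^r$, by the Cauchy--Schwarz inequality and the Hardy--Littlewood maximal theorem along orbits.
Let $\mathbf{h}$ and $\widetilde{\mathbf{h}}$ be the step functions on $[0,1)$ that correspond to $\mathbf{h}_I$ and $\widetilde{\mathbf{h}}_I$, and put
$$ \Theta(u):=\int_{\R}\widetilde{\mathbf{h}}(v)\,\mathbf{h}(v+u)\,dv,\qquad K_\sigma(n):=\frac1\sigma\Theta\Big(\frac n\sigma\Big),
\qquad \Xi(v):=8\int_0^v\Theta(u)\,du . $$
The function $\Theta$ is odd, Lipschitz, and supported in $[-1,1]$. Moreover,
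$$ \int_0^1\Theta(u)\,du=-\int_0^1\widetilde{\mathbf{h}}(v)\min\{v,1-v\}\,dv=\frac18 , $$
so that $\Xi(v)=1$ for $v\geq1$, while $|\Xi(v)|\lesssim v$ for $v\geq0$.
If $\omega$ is uniformly distributed modulo $N_0$, then the average of $\Delta_k^{\varphi}(f,g)(x)$ over $\omega$ is
\begin{equation}\label{eqgridaverage}
\sum_{n\in\Z} f(T^n x)\,g(S^n x)\,e(\varphi(\pi(x)+n))\,K_{N_k}(n) .
\end{equation}

Let $L\geq2$ be the least integer with $4^L\geq b/a$ and put $\ell_0:=aL$.
The terms with $a\leq|n|<4\ell_0$ contribute $\lesssim(\log L)M(f,g)$ to $\mathcal{C}_{a,b}(f,g)$, so suppose that $4\ell_0\leq a'\leq b'\leq b$.
Choose $\sigma_i=4^{j_i}\ell_0$, with $1\leq j_1\leq j_2\leq L$, such that $\sigma_1\leq a'<4\sigma_1$ and $\sigma_2\leq b'<4\sigma_2$.
For $n\neq0$ we have
$$ 8\int_1^4\sum_{j_1\leq j<j_2}K_{4^j\rho\ell_0}(n)\,\frac{d\rho}{\rho}
=8\int_{\sigma_1}^{\sigma_2}K_\sigma(n)\,\frac{d\sigma}{\sigma}
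=\frac{\Xi(|n|/\sigma_1)-\Xi(|n|/\sigma_2)}{n}. $$
This differs from $\one_{\{a'\leq|n|\leq b'\}}/n$ by $O(\sum_{i=1}^2\sigma_i^{-1}\one_{\{|n|\leq4\sigma_i\}})$, which produces an error $O(M(f,g))$.
Replacing $\rho\ell_0$ with the integer $\ell=\lfloor\rho\ell_0\rfloor$ produces an error $O(M(f,g)/\ell_0)$ for each of the at most $L\leq\ell_0$ values of $j$.
By (\ref{eqgridaverage}), we conclude that $\mathcal{C}_{a,b}(f,g)$ is dominated by $(\log L)M(f,g)$
plus an average, over $\rho$ and $\omega$, of the operators from Theorem \ref{theoremdyadic}.
Since $r>1$ and $\log L\lesssim\log\log(16b/a)$, Estimate (\ref{eqmain}) follows.

\section{Interaction of the two filtrations}
\label{sectionfiltrations}

From now on a grid is fixed. The \emph{$T$-segment} of generation $k$ through $x\in G$ is
$$ \big\{T^{\,n-\pi(x)}x \,:\, n\in I_k(x)\big\}, $$
and \emph{$S$-segments} are defined analogously. Both have $N_k$ elements and diameter less than $N_k$.
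The $T$-segments of generation $k$ partition $G$, and these partitions become finer as $k$ increases.
Let $\E^T_k$ be the corresponding conditional expectations, and define $\E^S_k$ in the same way.
The two filtrations do not commute.
What we use instead is that a long enough alternating product of $\E_k^T$ and $\E_k^S$ spreads a point mass over a whole ball.

\begin{lemma}\label{lemmawords}
There is a positive integer $m$, depending only on $s$, such that for every $N\geq1$ the equation
$$ T^{a_1}S^{b_1}\cdots T^{a_m}S^{b_m}=\mathrm{id} $$
has $\lesssim N^{2m-D}$ solutions in integers $a_i,b_i\in[-N,N]$.
\end{lemma}

\begin{proof}
We use the following consequence of \cite[Theorem 1.2 and Corollary 1.3]{BHB}.
Given positive integers $r_2,\ldots,r_s$, there is an $n_0$ with this property.
For $2\leq j\leq s$, let $\Phi_j$ be a system of $r_j$ integral forms of degree $j$ in $n$ variables, and suppose that the variety
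$$ \Sigma_j:=\{z\in\mathbb{C}^n \,:\, \textrm{the Jacobian matrix of $\Phi_j$ at $z$ has rank less than } r_j\} $$
has dimension less than $n-n_0$.
Then $\Phi_2,\ldots,\Phi_s$ have $O(N^{n-2r_2-\cdots-sr_s})$ common integer zeros in $[-N,N]^n$, with a constant depending on the forms.

Let $\mathfrak{n}=\mathfrak{n}_1\oplus\cdots\oplus\mathfrak{n}_s$ be the free nilpotent Lie algebra over $\mathbb{Q}$ with generators $X,Y$.
The assignment $T\mapsto\exp X$, $S\mapsto\exp Y$ defines a homomorphism on $G$, and
$$ \log\big(\exp(a_1X)\exp(b_1Y)\cdots\exp(a_mX)\exp(b_mY)\big)=\sum_{j=1}^{s}\Phi_j(a,b), $$
where $\Phi_j$ is a homogeneous polynomial of degree $j$ with coefficients in $\mathfrak{n}_j$.
After choosing a basis and clearing denominators, $\Phi_j$ is a system of $r_j$ integral forms.
The equation $\Phi_1=0$ reads $\sum_ia_i=\sum_ib_i=0$.
We use it to eliminate $a_m,b_m$ and work on the resulting space $V$ of dimension $n=2m-2$.
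Since $n-2r_2-\cdots-sr_s=2m-D$, it remains to bound $\dim\Sigma_j$.

Let $m=2^{s+1}\nu$. Fix $j\geq2$ and a nonzero complex linear functional $\xi$ on $\mathfrak{n}_j$.
There is a bracket $Z=[Z_1,[Z_2,\ldots,Z_j]\ldots]$, with each $Z_i\in\{X,Y\}$, such that $\xi(Z)\neq0$.
The corresponding iterated group commutator $w(t)$ of $\exp(tZ_1),\ldots,\exp(tZ_j)$ is a product of fewer than $2^{s+1}$ factors $\exp(\pm tX)$, $\exp(\pm tY)$,
and $\log w(t)$ equals $t^jZ$ plus terms of higher degree.
Thus the products $w(t_1)\cdots w(t_\nu)$ parametrize a $\nu$-dimensional linear subspace of $V$, on which
$$ \xi\circ\Phi_j=\xi(Z)\,(t_1^j+\cdots+t_\nu^j) . $$
The cone $\{z\in V:\nabla(\xi\circ\Phi_j)(z)=0\}$ meets this subspace only at the origin, so its dimension is at most $n-\nu$.
The variety $\Sigma_j$ is the union of these cones as $\xi$ ranges over a projective space of dimension $r_j-1$.
Hence $\dim\Sigma_j\leq n-\nu+r_j-1$, which is less than $n-n_0$ for large $\nu$.
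\end{proof}

\begin{lemma}\label{lemmaexpansion}
Let $P=\E_k^T$ and $Q=\E_k^S$, or the other way around.
\begin{itemize}
\item[(a)]
Every alternating product $QPQ\cdots$ with at least $2m+1$ factors has matrix entries $\lesssim N_k^{-D}$.
\item[(b)]
Let $U$ be a finitely supported function from $G$ to a real Hilbert space, such that $QU=U$ and $\langle U(x),U(y)\rangle\geq0$ for all $x,y$. Then
$$ \|PU\|_{\ell^2}^2\lesssim\|U\|_{\ell^2}^{2-2/m}\,\Big(N_k^{-D}\,\Big|\sum_{y\in G}U(y)\Big|^2\Big)^{1/m} . $$
\end{itemize}
\end{lemma}

\begin{proof}
(a) Multiplication by a doubly stochastic matrix does not increase the supremum of the entries, so it is enough to consider $Q(PQ)^m=(QPQ)^m$.
This operator is positive semidefinite, so we only need to bound its diagonal entries.
By symmetry let $Q=\E_k^S$.
A diagonal entry is at most $N_k^{-2m-1}$ times the number of solutions of $S^{b_0}T^{a_1}S^{b_1}\cdots T^{a_m}S^{b_m}=\mathrm{id}$ with $|a_i|,|b_i|<N_k$.
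Conjugation merges $b_0$ with $b_m$, so by Lemma \ref{lemmawords} that number is $\lesssim N_k\cdot N_k^{2m-D}$.

(b) By the spectral theorem and H\"{o}lder's inequality,
$$ \|PU\|_{\ell^2}^2=\langle QPQ\,U,U\rangle\leq\|U\|_{\ell^2}^{2-2/m}\,\big\langle(QPQ)^mU,U\big\rangle^{1/m} . $$
Now apply Part (a) and the nonnegativity of $\langle U(x),U(y)\rangle$.
\end{proof}

\section{Decomposition into paraproducts}
\label{sectionparaproducts}

In this section and the next one we fix finite sets $E_1,E_2\subseteq G$ and only consider pairs of functions with
\begin{equation}\label{eqrestricted}
|f|\leq\one_{E_1},\qquad |g|\leq\one_{E_2} .
\end{equation}
Let us denote
$$ \cN:=|E_1|^{1/p}|E_2|^{1/q},\qquad \cM:=\Big(\max_k\E_k^T\one_{E_1}\Big)^{1/2}\Big(\max_k\E_k^S\one_{E_2}\Big)^{1/2} . $$
Then $|\Delta_k^\varphi(f,g)|\leq\cM$, and Doob's inequality gives $\|\cM\|_{\ell^r}\lesssim\cN$.
We will also use that for any function $Y$ and $0<\varepsilon\leq1$,
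\begin{equation}\label{eqinterpolation}
|Y|\lesssim\cM\ \textrm{ and }\ \|Y\|_{\ell^2}^2\lesssim\varepsilon\,|E_1|^{1/2}|E_2|^{1/2}
\quad\textrm{imply}\quad \|Y\|_{\ell^r}\lesssim\varepsilon^{c}\cN .
\end{equation}
To see this, write $(\frac1p,\frac1q)$ as a proper convex combination of $(\frac14,\frac14)$ and a point $(\frac1{p_1},\frac1{q_1})\in(0,\frac12)^2$.
Then apply H\"{o}lder's inequality and the bound for $\cM$ with the exponents $p_1,q_1$.

The following proposition treats the operator without modulations.
It handles polynomially many pairs of functions at once, which is what we need in Section \ref{sectionphases}.

\begin{proposition}\label{propositionmany}
Let $A\geq1$. Suppose that we are given at most $L^A$ triples $(f^\iota,g^\iota,\Lambda^\iota)$,
where $f^\iota,g^\iota$ satisfy \emph{(\ref{eqrestricted})} and $\Lambda^\iota\subseteq\{0,\ldots,L-1\}$. Then
$$ \Big\|\max_\iota\Big|\sum_{k\in\Lambda^\iota}\Delta_k(f^\iota,g^\iota)\Big|\,\Big\|_{\ell^r}\lesssim(\log L)^4\,\cN , $$
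with a constant that also depends on $A$.
\end{proposition}

The proof occupies the rest of this section, in which constants may depend on $A$.
By bilinearity we can assume that all functions are real-valued.

\subsection{Cells}
Put $K:=\lceil L^{r+1}\rceil$. For each $0\leq k\leq L$ we construct a partition of $G$ into \emph{cells} of generation $k$.
Let $R:=KN_k$, let $z_1,z_2,\ldots$ be a maximal $R$-separated set, and choose an integer $\rho\in[R,2R)$ uniformly at random.
The cells are the sets $B(z_i,\rho)\setminus\bigcup_{j<i}B(z_j,\rho)$. Each has $\lesssim(KN_k)^D$ elements.
The ball $B(x,N_k)$ lies in a single cell unless $|\dist(x,z_i)-\rho|\leq N_k$ for some $i$.
By (\ref{eqgrowth}) only $O(1)$ of the $z_i$ are within distance $3R$ of $x$, so this has probability $\lesssim1/K$.

Call $x$ \emph{good} if for every $k$ the ball $B(x,N_k)$ lies in a single cell of generation $k$.
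A given point fails to be good with probability $\lesssim L/K\leq L^{-r}$.
Hence we can fix the partitions so that
$$ \sum_{x\textrm{ not good}}\big(L\,\cM(x)\big)^r\lesssim\cN^r . $$
From now on we only need to estimate the operator at good points.

\subsection{Least squares}
Fix $\iota$ and omit it from the notation. For $x\in G$ and $0\leq k\leq L$, let $\cD^T_k(x)$ be the set of all pairs $(j,y)$, with $0\leq j\leq k$ and $y\in G$,
such that some cell of generation $j$ contains both $y$ and the whole $T$-segment of generation $j$ through $x$.
Define $\cD^S_k(x)$ analogously. These finite sets increase with $k$.
The first one is constant on $T$-segments of generation $k$ and the second one on $S$-segments of generation $k$. Moreover,
\begin{equation}\label{eqsamedictionary}
\cD^T_k(x)=\cD^S_k(x)\quad\textrm{if $x$ is good}.
\end{equation}

Let $\cD$ be one of these sets and let $J\subseteq\Z$ be a finite interval.
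We regard $\ell^2(\cD)$ as a subspace of the fixed real Hilbert space $\ell^2(\{0,\ldots,L\}\times G)$, whose norm is written $|\cdot|$.
We equip $\LL^2(J)$ with the inner product $[F_1F_2]_J$. Define
$$ B\colon\ell^2(\cD)\to\LL^2(J),\qquad B\theta:=\sum_{(j,y)\in\cD}\theta(j,y)\,N_j^{-D/2}\,g_y , $$
and for $\lambda>0$ put
$$ \Gamma:=BB^*=\sum_{(j,y)\in\cD}N_j^{-D}\,g_y\otimes g_y,\qquad R_\lambda:=\lambda(\Gamma+\lambda)^{-1} . $$
Since $|g|\leq1$, we have
\begin{equation}\label{eqgammanorm}
\|\Gamma\|\leq\tr\Gamma\lesssim LK^D .
\end{equation}
For a function $F$ on $\Z$ consider the loss
$$ \mathcal{L}_{\lambda,J}(F,\theta):=\big[(F-\lambda^{-1/2}B\theta)^2\big]_J+|\theta|^2,\qquad\theta\in\ell^2(\cD) . $$
Its minimum, which we denote by $\mu_\lambda(F;J,\cD)$, is attained at
$$ \theta_\lambda(F;J,\cD):=\lambda^{1/2}B^*(\Gamma+\lambda)^{-1}F . $$
Comparing with $\theta=0$ and expanding the quadratic function around its minimum, we get
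\begin{equation}\label{eqconvexity}
|\theta_\lambda|^2\leq\mu_\lambda\leq[F^2]_J,\qquad
\mathcal{L}_{\lambda,J}(F,\theta)\geq\mu_\lambda+|\theta-\theta_\lambda|^2\quad\textrm{for all }\theta\in\ell^2(\cD).
\end{equation}

The identity $R_{2\lambda}-R_\lambda=\lambda\,\Gamma(\Gamma+2\lambda)^{-1}(\Gamma+\lambda)^{-1}$ can be written as
$$ \big[F_1\,(R_{2\lambda}-R_\lambda)F_2\big]_J=2^{-1/2}\big\langle\theta_{2\lambda}(F_1;J,\cD),\theta_\lambda(F_2;J,\cD)\big\rangle . $$
Let $\lambda_0=2^{-i_0}$ and $\lambda_1=2^{i_0}$, where $i_0=\lceil C_0\log L\rceil$ and $C_0$ is a large constant.
Telescoping over the $2i_0$ values $\lambda=\lambda_0,2\lambda_0,\ldots,\lambda_1/2$ gives our basic decomposition,
\begin{align}
[f_xg_x]_J={}&2^{-1/2}\sum_\lambda\big\langle\theta_{2\lambda}(f_x;J,\cD),\theta_\lambda(g_x;J,\cD)\big\rangle\nonumber\\
&+\big[f_x\,R_{\lambda_0}g_x\big]_J+\big[f_x\,(1-R_{\lambda_1})g_x\big]_J .\label{eqdecomposition}
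\end{align}
We apply it when $x$ is good, $\cD$ is the set (\ref{eqsamedictionary}), and $J$ is one of the children $J_1,\ldots,J_4$ of $I_k(x)$. Recall that
\begin{equation}\label{eqdeltachildren}
\Delta_k(f,g)(x)=\widetilde{\mathbf{h}}_{I_k(x)}(\pi(x))\,\frac14\sum_{i=1}^4h_i\,[f_xg_x]_{J_i},\qquad(h_1,h_2,h_3,h_4)=(1,1,-1,-1).
\end{equation}

\subsection{The two remainders}
By (\ref{eqgammanorm}) the last term in (\ref{eqdecomposition}) is $\lesssim LK^D\lambda_1^{-1}\cM(x)$.
For large $C_0$ its sum over $k$ is $\lesssim\cM(x)$, uniformly in $\iota$.

To treat the other remainder, fix $k$ and $i$. Put $Y(x):=[f_xR_{\lambda_0}g_x]_{J_i}$ for good $x$ and $Y(x):=0$ otherwise. We claim that
\begin{equation}\label{eqlowremainder}
\|Y\|_{\ell^2}^2\lesssim\lambda_0^{1/(2m)}|E_1|^{1/2}|E_2|^{1/2} .
\end{equation}
Take a pair $(I,\cD)$ that equals $(I_k(x),\cD^S_k(x))$ for some good $x$, and let $J$ be the $i$-th child of $I$. The set
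$$ W^T:=\{y\in G \,:\, I_k(y)=I,\ \cD^T_k(y)=\cD\} $$
is a union of $T$-segments of generation $k$, and the analogous set $W^S$ is a union of $S$-segments.
Observe that $(k,y)\in\cD$ for every $y\in W^S$.
Define functions with values in the Hilbert--Schmidt operators on $\LL^2(J)$ by
$$ V(y):=\one_{W^T}(y)\,f_y\otimes f_y,\qquad U(y):=\one_{W^S}(y)\,R_{\lambda_0}g_y\otimes R_{\lambda_0}g_y . $$
Then $\E^T_kV=V$, $\E_k^SU=U$, and
$$ \|V\|_{\ell^2}^2\leq4|E_1\cap W^T|,\qquad \|U\|_{\ell^2}^2\leq\sum_y\tr U(y)\leq4|E_2\cap W^S| . $$
In the order of self-adjoint operators,
$$ 0\leq\sum_yU(y)\leq N_k^D\,R_{\lambda_0}\Gamma R_{\lambda_0}\leq N_k^D\lambda_0 , $$
so the squared Hilbert--Schmidt norm of $\sum_yU(y)$ is at most $4N_k^D\lambda_0|E_2\cap W^S|$.
Lemma \ref{lemmaexpansion}~(b) yields $\|\E_k^TU\|_{\ell^2}^2\lesssim\lambda_0^{1/m}|E_2\cap W^S|$. Therefore
\begin{align*}
\sum_{x\in W^T\cap W^S}Y(x)^2&\leq\sum_{x}\langle V(x),U(x)\rangle=\sum_{x}\big\langle V(x),\E_k^TU(x)\big\rangle\\
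&\lesssim\lambda_0^{1/(2m)}|E_1\cap W^T|^{1/2}|E_2\cap W^S|^{1/2} .
\end{align*}
As $(I,\cD)$ varies, the sets $W^T$ are disjoint, the sets $W^S$ are disjoint, and their intersections cover all good points.
The Cauchy--Schwarz inequality gives (\ref{eqlowremainder}).

Since $|Y|\leq4\cM$, we obtain $\|Y\|_{\ell^r}\lesssim\lambda_0^c\,\cN$ from (\ref{eqinterpolation}).
There are at most $4L^{A+1}$ choices of $k,i,\iota$, so for large $C_0$ all of these remainders together contribute $\lesssim\cN$.

\subsection{Quadratic variation of the coefficients}
Let $\E_k$ stand for either of the two filtrations, let $E\subseteq G$ be finite, and put $w_k:=\max_{j\leq k}\E_j\one_E$.
A sequence of nonnegative functions $(a_k)_{0\leq k\leq L}$ will be called \emph{admissible} if
$$ \E_ka_k=a_k\quad\textrm{and}\quad\E_k\sum_{j\geq k}a_j\leq5w_k\qquad\textrm{for each }k. $$
A sequence of Hilbert space valued functions $(d_k)_{0\leq k<L}$ will be called an \emph{admissible difference sequence} if
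$\E_{k+1}d_k=d_k$, $\E_kd_k=0$, and $|d_k|^2\leq a_k$ for some admissible sequence $(a_k)$.
The next lemma is a variant of the John--Nirenberg inequality.

\begin{lemma}\label{lemmamaximum}
For any $L^A$ or fewer admissible sequences $(a_k^\iota)$ and admissible difference sequences $(d_k^\iota)$ we have
\begin{align*}
\Big\|\max_\iota\Big(\sum_ka_k^\iota\Big)^{1/2}\Big\|_{\ell^p}&\lesssim(\log L)^{1/2}|E|^{1/p},\\
\Big\|\max_\iota\Big|\sum_kd_k^\iota\Big|\,\Big\|_{\ell^p}&\lesssim(\log L)^{3/2}|E|^{1/p}.
\end{align*}
The same holds with $q$ in place of $p$.
\end{lemma}

\begin{proof}
Let $n:=\lceil\max\{p,A\log L\}\rceil$. For $0<t\leq1$ put $a_k':=a_k\one_{\{w_k\leq t\}}$ and $d_k':=d_k\one_{\{w_k\leq t\}}$.
Since $w_k$ increases with $k$, we have $\E_k\sum_{j\geq k}a_j'\leq5t$. Also, $\sum_{x}\sum_ka_k(x)\leq5|E|$.
We bound $(\sum_ka_k')^n$ by $n!\sum_{k_1\leq\cdots\leq k_n}a'_{k_1}\cdots a'_{k_n}$ and take conditional expectations, starting from the last factor. This gives
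$$ \sum_{x\in G}\Big(\sum_ka_k'(x)\Big)^n\leq(5nt)^n\,\frac{|E|}{t} . $$
Burkholder's inequality \cite{Bur} for Hilbert space valued martingales states that
$\|\sum_kd_k'\|_{\ell^{2n}}\leq(2n-1)\|(\sum_k|d_k'|^2)^{1/2}\|_{\ell^{2n}}$, so
$$ \sum_{x\in G}\Big|\sum_kd_k'(x)\Big|^{2n}\leq(20n^3t)^n\,\frac{|E|}{t} . $$
Let $W$ denote either $\max_\iota\sum_ka_k^\iota/(15n)$ or $\max_\iota|\sum_kd_k^\iota|^2/(60n^3)$.
The truncation has no effect outside the set $\{w_L>t\}$, which has at most $|E|/t$ elements and is empty when $t=1$.
Since $L^A3^{-n}\leq1$, Chebyshev's inequality gives
$$ |\{W>t\}|\leq2|E|/t\quad\textrm{for }t\leq1,\qquad|\{W>t\}|\leq t^{-n}|E|\quad\textrm{for }t\geq1 . $$
As $1<p/2\leq n/2$, integration in $t$ yields $\sum_xW(x)^{p/2}\lesssim|E|$.
\end{proof}

Now fix $\lambda$ and define, for all $x\in G$,
\begin{align*}
u_k(x)&:=\theta_{2\lambda}\big(f_x;I_k(x),\cD_k^T(x)\big), & \alpha_{k,i}(x)&:=\theta_{2\lambda}\big(f_x;J_i,\cD_k^T(x)\big)-u_k(x),\\
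v_k(x)&:=\theta_{\lambda}\big(g_x;I_k(x),\cD_k^S(x)\big), & \beta_{k,i}(x)&:=\theta_{\lambda}\big(g_x;J_i,\cD_k^S(x)\big)-v_k(x),
\end{align*}
where $J_1,\ldots,J_4$ are the children of $I_k(x)$, and $\alpha_{L,i}=\beta_{L,i}=0$.
The functions in the first row are constant on $T$-segments of generation $k$, and those in the second row on $S$-segments.

\begin{lemma}\label{lemmaadmissible}
The following sequences are admissible for $(\E_k^T)$ and $E=E_1$:
\begin{itemize}
\item[(a)] $a_k=\frac14\sum_{i=1}^4|\alpha_{k,i}|^2$;
\item[(b)] for any fixed $j\geq0$, the sequence with $a_0=|u_0|^2$, with $a_k=|u_k-u_{k-2^j}|^2$ if $k$ is a positive multiple of $2^j$, and with $a_k=0$ otherwise.
\end{itemize}
The same holds for $\beta_{k,i}$ and $v_k$, with $(\E_k^S)$ and $E=E_2$.
\end{lemma}

\begin{proof}
Put $\mu_k(x):=\mu_{2\lambda}(f_x;I_k(x),\cD_k^T(x))$, so that $|u_k|^2\leq\mu_k\leq\E_k^T\one_{E_1}$.
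Let $k<k'$. Since $u_k(x)\in\ell^2(\cD^T_{k'}(x))$, Inequality (\ref{eqconvexity}) gives
$$ \mathcal{L}_{2\lambda,I_{k'}(x)}(f_x,u_k(x))\geq\mu_{k'}(x)+|u_{k'}(x)-u_k(x)|^2 . $$
Both $f_x$ and $u_k(x)$ are constant on a $T$-segment of generation $k$, so the average of the left-hand side over that segment is $\mu_k$. Hence
\begin{equation}\label{eqsupermartingale}
\E_k^T|u_{k'}-u_k|^2\leq\mu_k-\E_k^T\mu_{k'} .
\end{equation}
In the same way,
$$ \frac14\sum_{i=1}^4|\alpha_{k,i}|^2\leq\mu_k-\frac14\sum_{i=1}^4\mu_{2\lambda}\big(f_x;J_i,\cD_k^T(x)\big)\leq\mu_k-\E_k^T\mu_{k+1}, $$
because enlarging $\cD$ decreases the minimum. Telescoping proves (a).

For (b), fix $k$ and let $k'$ be the least multiple of $2^j$ with $k'\geq k$. We can assume that $k'\leq L$.
The bound on $|u_k|^2$ gives $\E_k^Ta_{k'}\leq4w_k$.
By (\ref{eqsupermartingale}) the later terms contribute at most $\E_k^T\mu_{k'}\leq w_k$.
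\end{proof}

\subsection{Summation of the paraproducts}
Let us substitute the term of (\ref{eqdecomposition}) with the given $\lambda$ into (\ref{eqdeltachildren}) and sum over $k\in\Lambda$.
The inner products $\langle u_k,v_k\rangle$ cancel, since $\sum_ih_i=0$. Up to the factor $2^{-1/2}$, what remains is
\begin{equation}\label{eqparaproducts}
\sum_{k<L}\langle u_k,d_k^S\rangle+\sum_{k<L}\langle d_k^T,v_k\rangle+O\Big(\sum_{k<L}\sum_{i=1}^4|\alpha_{k,i}||\beta_{k,i}|\Big),
\end{equation}
where
$$ d_k^S(x):=\one_\Lambda(k)\,\widetilde{\mathbf{h}}_{I_k(x)}(\pi(x))\,\frac14\sum_{i=1}^4h_i\,\beta_{k,i}(x), $$
and $d_k^T$ is defined in the same way from $\alpha_{k,i}$.
Since $\widetilde{\mathbf{h}}_I$ has mean zero, Lemma \ref{lemmaadmissible}~(a) shows that $(d_k^S)$ and $(d_k^T)$
are admissible difference sequences for their respective filtrations.
By the Cauchy--Schwarz inequality and Lemma \ref{lemmamaximum}, the maximum over $\iota$ of the last term in (\ref{eqparaproducts}) has $\ell^r$ norm $\lesssim(\log L)\cN$.

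For the first paraproduct we expand $k$ in binary and obtain
$$ \sum_{k<L}\langle u_k,d_k^S\rangle=\Big\langle u_0,\sum_{k<L}d_k^S\Big\rangle
+\sum_{j\geq0\,:\,2^j<L}\ \sum_{\substack{i\textrm{ odd}\\ 0<i2^j<L}}\Big\langle u_{i2^j}-u_{(i-1)2^j},\sum_{k\in\Omega_{j,i}}d_k^S\Big\rangle, $$
where $\Omega_{j,i}:=\{k<L:\,i2^j\leq k<(i+1)2^j\}$. For each $j$ the sum over $i$ is at most
$$ \Big(\sum_i|u_{i2^j}-u_{(i-1)2^j}|^2\Big)^{1/2}\ \Big(\sum_i\Big|\sum_{k\in\Omega_{j,i}}d_k^S\Big|^2\Big)^{1/2} . $$
The first factor is covered by Lemma \ref{lemmaadmissible}~(b).
The second one is the norm of the sum of an admissible difference sequence,
obtained by placing the blocks $\Omega_{j,i}$ in mutually orthogonal copies of the Hilbert space.
By Lemma \ref{lemmamaximum} and H\"{o}lder's inequality, the maximum of the product over $\iota$ has $\ell^r$ norm $\lesssim(\log L)^2\cN$.
The term with $u_0$ and the second paraproduct are estimated in the same way.
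There are $O(\log L)$ values of $j$ and $O(\log L)$ values of $\lambda$.
This completes the proof of Proposition \ref{propositionmany}.

\section{Selection of the phases}
\label{sectionphases}

We now prove Theorem \ref{theoremdyadic}. To linearize the operator, choose for each $x\in G$ a polynomial $\varphi_x\in\mathcal{P}_d$ and integers $k_0(x)\leq k_1(x)$, and put
$$ Z_k(x):=\Delta_k^{\varphi_x}(f,g)(x) . $$
By the multilinear Marcinkiewicz interpolation theorem (see \cite[Chapter 3]{Thi}) it is enough to show that
\begin{equation}\label{eqlinearized}
\Big\|\sum_{k_0(x)\leq k<k_1(x)}Z_k(x)\Big\|_{\ell^r}\lesssim(\log L)^4\,\cN
\end{equation}
for all $f,g$ satisfying (\ref{eqrestricted}) and all exponents in the open range (\ref{eqexponents}).

\subsection{Splitting the phase at a single scale}
A \emph{splitting} of generation $k$ is a pair of maps $x\mapsto\varphi^T_x$ and $x\mapsto\varphi_x^S$ from $G$ to $\mathcal{P}_d$,
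where the first map is constant on $T$-segments and the second one is constant on $S$-segments of generation $k$.
We say that the splitting \emph{covers} $x$ with constant $H$ if the polynomial $\psi=\varphi_x-\varphi_x^T-\varphi_x^S$ satisfies
\begin{equation}\label{eqcovered}
|e(\psi(n))-e(\psi(n'))|\leq H\,\frac{|n-n'|}{N_k}\qquad\textrm{for all }n,n'\in I_k(x).
\end{equation}

\begin{proposition}\label{propositionsplitting}
There is a constant $C_1$ such that for each $0\leq k<L$ and $0<\delta\leq1/2$ one can find at most $\delta^{-C_1}$ splittings of generation $k$ with the following property.
The set $\mathcal{U}_k$ of points that none of them covers with constant $\delta^{-C_1}$ satisfies
$$ \sum_{x\in\mathcal{U}_k}|Z_k(x)|^2\lesssim\delta^{c}\,|E_1|^{1/2}|E_2|^{1/2} . $$
\end{proposition}

\begin{proof}
Write $N=N_k$, $P=\E_k^T$, and $Q=\E_k^S$.
For each interval $I$ of generation $k$ take a maximal $N$-separated subset of $\pi^{-1}(I)$,
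and for each of its points $z$ call $\pi^{-1}(I)\cap B(z,N)$ a \emph{box}. The boxes cover $G$.

\emph{Step 1.} Let $\mathcal{B}$ be a box over $I$, and let $E\subseteq\mathcal{B}$ be a set with $|E|\geq\delta^2N^D$ on which $|Z_k|\geq\delta$.
We claim that some splitting covers at least $\delta^CN^D$ points of $E$ with constant $\delta^{-C}$.

For $n\in I$ let $F_n(x):=\one_E(x)\zeta(x)e(\varphi_x(n))$, where the unimodular numbers $\zeta(x)$ are chosen so that
$$ \sum_{x\in E}|Z_k(x)|=\frac1N\sum_{n\in I}\mathbf{h}_I(n)\sum_{x\in G}F_n(x)f_x(n)g_x(n) . $$
We can restrict $x\mapsto f_x(n)$ to the $T$-segments that meet $\mathcal{B}$, and $x\mapsto g_x(n)$ to the $S$-segments that meet $\mathcal{B}$.
These restrictions are fixed by $P$ and $Q$ respectively, and have $\ell^2$ norms $\lesssim N^{D/2}$.
Regarding $F_n$ as a multiplication operator, we see that the average over $n\in I$ of $\|PF_nQ\|$ is $\gtrsim\delta^3$.
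With $\nu:=2m+1$ it follows that
$$ \frac1N\sum_{n\in I}\tr\big((F_nQ\overline{F_n}P)^\nu\big)\geq\frac1N\sum_{n\in I}\|PF_nQ\|^{2\nu}\gtrsim\delta^{6\nu} . $$

A \emph{cycle} is a tuple $(x_1,\ldots,x_{2\nu})$ in which $x_i$ and $x_{i+1}$ lie on a common $S$-segment for odd $i$
and on a common $T$-segment for even $i$, where $x_{2\nu+1}=x_1$.
Its \emph{phase} is the polynomial $\sum_i(-1)^{i-1}\varphi_{x_i}$. Expanding the trace gives
$$ N^{-2\nu}\sum_{\textrm{cycles in }E}\big|[e(\textrm{phase})]_I\big|\gtrsim\delta^{6\nu} . $$
By Lemma \ref{lemmaexpansion}~(a) there are $\lesssim N^{2\nu}$ cycles in $E$.
Call a cycle \emph{resonant} if $|[e(\textrm{phase})]_I|\geq\eta$, where $\eta:=c\,\delta^{6\nu}$.
If $c$ is small, then $\gtrsim\eta N^{2\nu}$ cycles in $E$ are resonant.

A cycle with $x_1=x$ and $x_{\nu+1}=z$ consists of two halves, $(x_2,\ldots,x_\nu)$ and $(x_{\nu+2},\ldots,x_{2\nu})$, which can be chosen independently.
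The set of possible first halves depends only on $z$ and on the $S$-segment of $x$.
The set of possible second halves depends only on $z$ and on the $T$-segment of $x$.
By Lemma \ref{lemmaexpansion}~(a) each of these sets has $\lesssim N^{\nu-D}$ elements.
Let $\varrho(x,z)$ be the proportion of resonant cycles among all cycles with $x_1=x$ and $x_{\nu+1}=z$, or zero if there are none.
Then $\sum_{x,z\in E}\varrho(x,z)\gtrsim\eta N^{2D}$, so we can fix $z$ with
$$ \sum_{x\in E}\varrho(x,z)\gtrsim\eta N^D . $$
Choose, uniformly and independently, a first half for each $S$-segment and a second half for each $T$-segment that has one. On these segments set
$$ \varphi^S:=\sum_{i=2}^{\nu+1}(-1)^i\varphi_{x_i},\qquad\varphi^T:=\sum_{i=\nu+2}^{2\nu}(-1)^i\varphi_{x_i}, $$
and use the zero polynomial on the remaining ones.
Taking the expectation, we find a splitting such that $\psi=\varphi_x-\varphi_x^T-\varphi_x^S$ satisfies $|[e(\psi)]_I|\geq\eta$ for $\gtrsim\eta N^D$ points $x\in E$.

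Write $I=\{t+1,\ldots,t+N\}$ and $\psi(t+n)=\sum_{j=0}^d\psi_j\binom nj$.
Weyl's inequality, in the form of \cite[Proposition 4.3]{GT}, states that if $|[e(\psi)]_I|\geq\eta$, then there are integers $1\leq b\lesssim\eta^{-C}$ and $a_1,\ldots,a_d$ such that
$$ |\psi_j-a_j/b|\lesssim\eta^{-C}N^{-j}\qquad\textrm{for }1\leq j\leq d . $$
By the pigeonhole principle, $b$ and the residues of the $a_j$ modulo $b$ are the same for at least $\delta^CN^D$ of our points.
Choose representatives of these residues and add the polynomial $n\mapsto\sum_{j\geq1}\frac{a_j}{b}\binom{n-t}{j}$ to $\varphi^T$.
At those points the increments of the new $\psi$ on $I$ are $O(\eta^{-C}/N)$ modulo $1$. This gives (\ref{eqcovered}) and proves the claim.

\emph{Step 2.} In each box $\mathcal{B}$ we repeatedly apply Step 1 to the set of points with $|Z_k|\geq\delta$ that are not yet covered.
After $\lesssim\delta^{-C}$ repetitions, fewer than $\delta^2N^D$ such points remain.
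By (\ref{eqgrowth}) the boxes can be divided into $O(1)$ classes such that no segment of generation $k$ meets two boxes of the same class.
Splittings found for different boxes of one class can therefore be merged.
We obtain at most $\delta^{-C_1}$ splittings such that
\begin{equation}\label{eqboxfirst}
\sum_{x\in\mathcal{B}\cap\mathcal{U}_k}|Z_k(x)|^2\lesssim\delta^2N^D\qquad\textrm{for every box }\mathcal{B} .
\end{equation}

\emph{Step 3.} For $\mathcal{B}=\pi^{-1}(I)\cap B(z,N)$ put $\mathcal{B}^*:=\pi^{-1}(I)\cap B(z,2N)$ and $\tau_i:=N^{-D}|E_i\cap\mathcal{B}^*|$.
On $\mathcal{B}$ we have $|Z_k|^2\leq UV$, where $V:=P\one_{E_1\cap\mathcal{B}^*}$ and $U:=Q\one_{E_2\cap\mathcal{B}^*}$.
By Lemma \ref{lemmaexpansion}~(b),
$$ \sum_{x\in\mathcal{B}}|Z_k(x)|^2\leq\|V\|_{\ell^2}\|PU\|_{\ell^2}\lesssim N^D\tau_1^{1/2}\tau_2^{1/2+1/(2m)} . $$
The same holds with $\tau_1$ and $\tau_2$ interchanged, so this sum is $\lesssim N^D(\tau_1\tau_2)^{1/2+1/(4m)}$.
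A weighted geometric mean with (\ref{eqboxfirst}) gives
$$ \sum_{x\in\mathcal{B}\cap\mathcal{U}_k}|Z_k(x)|^2\lesssim\delta^c\,|E_1\cap\mathcal{B}^*|^{1/2}|E_2\cap\mathcal{B}^*|^{1/2} . $$
The sets $\mathcal{B}^*$ have bounded overlap, so it remains to sum over the boxes and apply the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Proof of Theorem \ref{theoremdyadic}}
Apply Proposition \ref{propositionsplitting} for each $k$, with $\delta=L^{-C_2}$.
If $C_2$ is large, then (\ref{eqinterpolation}) gives
\begin{equation}\label{equncovered}
\sum_{k<L}\|Z_k\one_{\mathcal{U}_k}\|_{\ell^r}\lesssim\cN .
\end{equation}
With each of the at most $L\delta^{-C_1}$ selected splittings we associate the functions
$$ \widetilde f(y):=f(y)\,e\big(\varphi^T_y(\pi(y))\big),\qquad\widetilde g(y):=g(y)\,e\big(\varphi_y^S(\pi(y))\big), $$
which still satisfy (\ref{eqrestricted}). Let $w\lesssim\log L$ be a positive integer with $4^w\geq L\delta^{-C_1}$.

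Fix $x$ and let $\kappa$ be the least $k$ such that $x\notin\mathcal{U}_k$, or $\kappa=L$ if there is no such $k$.
The terms of (\ref{eqlinearized}) with $k<\kappa$ are accounted for by (\ref{equncovered}).
Those with $\kappa\leq k<\kappa+w$ contribute at most $w\cM(x)$.

For the remaining terms take a selected splitting of generation $\kappa$ that covers $x$, and let $\psi$ be as in (\ref{eqcovered}).
Since $\varphi^T$ and $\varphi^S$ are constant on the respective segments through $x$,
$$ f_x\,g_x\,e(\varphi_x)=\widetilde f_x\,\widetilde g_x\,e(\psi)\qquad\textrm{on }I_\kappa(x) . $$
If $k\geq\kappa+w$, then $e(\psi)$ differs on $I_k(x)$ from the constant $e(\psi(\pi(x)))$ by at most $\delta^{-C_1}4^{-w}\leq1/L$. Hence
$$ Z_k(x)=e(\psi(\pi(x)))\,\Delta_k(\widetilde f,\widetilde g)(x)+O\big(\cM(x)/L\big) . $$
These terms therefore contribute at most
$$ O(\cM(x))+\max\Big|\sum_{k\in\Lambda}\Delta_k(\widetilde f,\widetilde g)(x)\Big| , $$
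where the maximum is over all selected splittings and all intervals $\Lambda\subseteq\{0,\ldots,L-1\}$.
There are at most $L^{3+C_1C_2}$ such choices, so Proposition \ref{propositionmany} applies.
This proves (\ref{eqlinearized}), and with it Theorems \ref{theoremdyadic} and \ref{theoremmain}.

\section{Consequences and the role of nilpotency}
\label{sectionconsequences}

\subsection{Proof of Theorem \ref{theoremconsequences}}
(a) Put $b_j:=\lceil\exp(\exp(2^j))\rceil$ for $j\geq0$, so that $b_0=16$. By Theorem \ref{theoremmain} the function
$$ \sum_{j\geq0}2^{-j\gamma}\,\mathcal{C}_{1,b_{j+1}}(f,g) $$
has $\LL^r$ norm $\lesssim\sum_j2^{-j(\gamma-4)}\|f\|_{\LL^p}\|g\|_{\LL^q}$. In particular, this series converges almost everywhere.
The weight $(\log\log n)^{-\gamma}$ is decreasing and at most $2^{-j\gamma}$ for $n\geq b_j$.
By summation by parts, the $j$-th term of the series dominates the weighted sum over $a'\leq|n|\leq b'$, for all $b_j\leq a'\leq b'\leq b_{j+1}$ and all $\varphi$.
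This gives the uniform convergence and the maximal estimate.
The last assertion holds because the terms of the series tend to zero.

(b) Apply Theorem \ref{theoremmain} to $T^{1/n}$ and $S^{1/n}$.
The map $t\mapsto(f\circ T^t)(g\circ S^t)$ is continuous into $\LL^r(X)$,
so for fixed $\varphi,a',b'$ the resulting Riemann sums converge in $\LL^r(X)$ to the integral as $n\to\infty$.
This proves the estimate for the maximum over any finite set of triples $(\varphi,a',b')$.
For almost every $x$ the integral depends continuously on the triple, so monotone convergence completes the proof.

\subsection{A counterexample}
For solvable groups there is no cancellation at all. The following example is of the same kind as those in \cite{BL}.
Let $X=\{-1,1\}^{\Z}$ carry the uniform product measure and let $S$ be the shift, $(Sx)_j=x_{j+1}$.
Let $U$ change the signs of all coordinates with negative indices and put $T:=USU$.
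Then $TS^{-1}$ changes the sign of a single coordinate, so $T$ and $S$ generate the lamplighter group, which is metabelian.
For $f(x)=g(x)=x_0$ and $n\neq0$ we have $f(T^nx)g(S^nx)=\operatorname{sgn}n$. Consequently,
$$ \sum_{1\leq|n|\leq N}\frac{f(T^nx)\,g(S^nx)}{n}\geq2\log N\qquad\textrm{for every }x\in X . $$

The condition $p,q>2$ cannot be relaxed to $p=q=2$ either.
If $T=S$ is the shift on $\Z$ and $f=g=\one_{\{0\}}$, then the same sum has $\ell^1$ norm at least $2\log N$.

We close by locating the remaining loss.
Two of the four factors $\log L$ come from the maxima in Lemma \ref{lemmamaximum}.
The other two count the values of the penalty $\lambda$ and the block lengths $2^j$ in the paraproducts.
Each of these pieces is estimated separately, and they are added by the triangle inequality.
A bound independent of $L$ by this method would require orthogonality between the pieces,
and we have not been able to establish it, even for (\ref{eqheisenberg}).

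\end{document}
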